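# A non-Hilbertian Banach space all of whose subspaces have local unconditional structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a reflexive Banach space $\mathfrak X$ with a symmetric basis, not isomorphic to a Hilbert space, such that $\mathfrak X\oplus Y$ is isomorphic to $\mathfrak X$ for every closed subspace $Y$ of $\mathfrak X$. Hence a space all of whose subspaces have local unconditional structure need not be Hilbertian. In the other direction, we prove that a Banach space all of whose subspaces and quotients have unconditional bases is isomorphic to a Hilbert space.

## Introduction

This paper concerns the structure that all subspaces of a Banach space can have in common. Argyros and Motakis [AM] showed how rich and conditional this structure can be. Their space is hereditarily indecomposable, and each of its infinite dimensional subspaces admits every subsymmetric sequence as a spreading model. We study the opposite end of Gowers' classification program [G], to which that example belongs. Must every non-Hilbertian space have a subspace in which unconditionality fails?

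The precise question is whether a space must be isomorphic to a Hilbert space if each of its subspaces has an unconditional basis, or merely local unconditional structure (l.u.st.) in the sense of Gordon and Lewis [GL]. Both versions are recorded as a major open question in [ACK].

There has been considerable evidence for a positive answer. Komorowski and Tomczak-Jaegermann proved that a space with an unconditional basis and finite cotype contains either $\ell_2$ or a subspace without l.u.st. [KT1]. Together with Gowers' dichotomy, this solved the homogeneous space problem. They also proved that $X$ is Hilbertian if every subspace of $\ell_2(X)$ has l.u.st. [KT2]. We show that the answer for l.u.st. is negative.

**Theorem A.** *There is a reflexive Banach space $\mathfrak X$ with a $1$-symmetric basis, not isomorphic to a Hilbert space, such that $\mathfrak X\oplus Y\simeq\mathfrak X$ for every closed subspace $Y$ of $\mathfrak X$. In particular, every subspace of $\mathfrak X$ is isomorphic to a complemented subspace of a space with an unconditional basis, and so has l.u.st.*

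Two earlier works come closest. Casazza and Kalton [CK] found a non-Hilbertian Orlicz sequence space in which every subspace having an unconditional decomposition into spaces of bounded dimension has an unconditional basis. Like theirs, our space is a symmetric space slightly smaller than $\ell_2$, but we treat arbitrary subspaces. Johnson and Szankowski [JS] constructed a non-Hilbertian symmetric space all of whose subspaces have the approximation property. They also constructed a non-Hilbertian space containing a complemented copy of each of its subspaces. Theorem A obtains the latter property in a space with an unconditional basis, which is what yields l.u.st.

Our second result shows that examples with an unconditional basis occur on only one side of $\ell_2$.

**Theorem B.** *Let $X$ have an unconditional basis. If every subspace of $X$ has l.u.st., then disjointly supported vectors in $X$ satisfy a lower $\ell_2$ estimate.*

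**Corollary C.** *For an infinite dimensional Banach space $X$ the following are equivalent.*

1. *$X$ is isomorphic to $\ell_2$.*
2. *Every subspace and every quotient of $X$ has an unconditional basis.*
3. *$X$ has type $2$ and every subspace of $X$ has an unconditional basis.*

We do not settle the version of the question in which only the subspaces are assumed to have unconditional bases. The space $\mathfrak X$ is a candidate for a counterexample, and many of its subspaces are isomorphic to $\mathfrak X$ itself (Proposition 6.2).

Section 1 collects the known results that we use. The space is defined in Section 2, and its elementary properties are derived in Section 3. Section 4 contains the main tool, a substitute for the resolvent of a positive matrix which is bounded on $\ell_1$. Sections 5 and 6 treat finite dimensional and arbitrary subspaces respectively. Theorem B and Corollary C are proved in Section 7, which is independent of Sections 2–6.

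## 1. Preliminaries

**Notation.** Scalars are real and subspaces are closed. We write $|x|$, $|x|_1$ and $|x|_\infty$ for the $\ell_2$, $\ell_1$ and $\ell_\infty$ norms. For a matrix $T$, $\|T\|_1$ is its norm as an operator between $\ell_1$ spaces. Unless stated otherwise, $\alpha\lesssim\beta$ means that $\alpha\le C\beta$ for an absolute constant $C$.

Convolution with $(2^{-m})_{m\ge0}$ gives Hardy's inequality: for $\alpha_i\ge0$,
$$\sum_j4^j\Big(\sum_{i\ge j}\alpha_i\Big)^2\le4\sum_j4^j\alpha_j^2.\tag{1}$$

**Local unconditional structure.** Let $\operatorname{lust}(X)$ be the infimum of all $\lambda$ with the following property. For every finite dimensional $F\subset X$, the inclusion $F\to X$ factors as $UV$ through a finite dimensional space with a $1$-unconditional basis, with $\|U\|\|V\|\le\lambda$. The space $X$ has l.u.st. if $\operatorname{lust}(X)<\infty$.

Spaces with an unconditional basis have l.u.st., and $\operatorname{lust}(PX)\le\|P\|\operatorname{lust}(X)$ for every projection $P$. If $F$ is finite dimensional and $\operatorname{lust}(F)<\lambda$, then $I_F=\sum_\tau y_\tau^*\otimes y_\tau$, where
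$$\sum_\tau|y_\tau^*(y)|\,|y^*(y_\tau)|\le\lambda\|y\|\|y^*\|\qquad(y\in F,\ y^*\in F^*).\tag{2}$$

The space $L_1$ has a subspace without l.u.st. ([Ke], [B]). Consequently the constants $\operatorname{lust}(F)$, for $F\subset\ell_1^n$ and $n\in\mathbb N$, are unbounded.

**Type, cotype and lattices.** The following facts are needed only in Section 7.

A space that does not contain $\ell_1^n$ uniformly has type $p$ for some $p>1$ and has finite cotype. The dual of a space of type $p$ has cotype $p/(p-1)$ (see [MS]).

In a Banach lattice of finite cotype, Maurey's inequality holds for independent random signs $\epsilon_k$:
$$\mathbb E\Big\|\sum_k\epsilon_kx_k\Big\|\le C\Big\|\Big(\sum_kx_k^2\Big)^{1/2}\Big\|.\tag{3}$$
Here $C$ depends only on the cotype and its constant [LT, II, Sections 1.d and 1.f].

Finally, let $\mathbb R^n$ carry a $1$-unconditional norm and let $(p_k)$ be a probability vector. By Lozanovskii's theorem [Lo], there are a vector $u\ge0$ and a functional $h\ge0$, both of norm one, with $u_kh_k=p_k$ for all $k$.

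## 2. The norm of the space $\mathfrak X$

Proposition 4.1, a statement about matrices that does not involve $\mathfrak X$, provides a function $\varepsilon\mapsto b(\varepsilon)\ge1$. Set $N_0=0$. Recursively choose integers $N_j$ and numbers $\varepsilon_j$ with
$$N_1\ge5^8,\qquad\varepsilon_j=8^{-j}N_j^{-4},\qquad N_{j+1}\ge9\,b(\varepsilon_j)^5N_j^8\qquad(j\ge1).\tag{4}$$
In particular $N_j\ge5^{8^j}$ and $N_{j+1}\ge4^jN_j^2$ for $j\ge1$.

**Definition 2.1.** For $x\in\ell_2$ put
$$\rho(x)=\sum_{j=0}^\infty4^j\operatorname{dist}_{\ell_2}(x,N_jB_{\ell_1})^2,\qquad\|x\|=\inf\{r>0:\rho(x/r)\le1\}.$$
The space $\mathfrak X$ is the closure of $c_{00}$ in $\{x\in\ell_2:\|x\|<\infty\}$.

The set $\{\rho\le1\}$ is a closed convex subset of $B_{\ell_2}$. It contains the unit vectors and is invariant under permutations and changes of sign. Hence $\mathfrak X$ is a Banach space with a normalized $1$-symmetric basis $(e_k)$, and $|x|\le\|x\|\le|x|_1$. By symmetry, we may use this norm over any countable index set.

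If $\|x\|\le1$, there are vectors $x_j$, supported in the support of $x$, such that
$$x_0=0,\qquad|x_j|_1\le N_j,\qquad\sum_{j\ge0}4^j|x-x_j|^2\le1.$$
We call $(x_j)_j$ an *approximating sequence* for $x$. Writing $|x|^2=\langle x,x-x_j\rangle+\langle x,x_j\rangle$ gives
$$|x|^2\le2^{-j}+N_j|x|_\infty\qquad(\|x\|\le1,\ j\ge0).\tag{5}$$
It follows that $n^{-1/2}\|e_1+\dots+e_n\|\to\infty$. All normalized unconditional bases of $\ell_2$ are equivalent, so $\mathfrak X$ is not isomorphic to a Hilbert space.

**The features of the space $\mathfrak X$.** Roughly, $\|x\|^2$ is the least energy $\sum4^j|x_{j+1}-x_j|^2$ of a path from $0$ to $x$ whose $j$-th point is controlled in $\ell_1$. Requiring the path to end in a given subspace gives a linear-quadratic control problem. We solve it backwards, by a version of the classical Riccati recursion which respects the $\ell_1$ constraints.

This produces a sequence of contractions $M_j$. As in Sz.-Nagy's dilation theory [SF], the defects of these contractions split a vector into components, one for each level. These components embed the subspace complementably into a space with an unconditional basis.

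## 3. Basic evaluations

All our upper estimates come from the following lemma. It allows the $\ell_1$ bounds in an approximating sequence to be shifted by one level.

**Lemma 3.1.** *Let $x\in\mathfrak X$ and $r\ge1$. Suppose that $x_0=0$, that $|x_j|_1\le N_{j+1}$ for all $j$, and that $\sum_{j\ge0}4^j|x-x_j|^2\le r^2$. Then $\|x\|\le3r$.*

*Proof.* We have $\rho(x/3r)\le(3r)^{-2}\big(|x|^2+\sum_{j\ge0}4^{j+1}|x-x_j|^2\big)\le5/9$. ∎

**Proposition 3.2.** *Let $F\subset\mathfrak X$ have dimension $n$, let $5^n\le N_j$, and put $\beta(F)=\max\{|x|:x\in F,\ \|x\|=1\}$. Then the Banach–Mazur distance satisfies $d(F,\ell_2^n)\lesssim1+2^j\beta(F)$.*

*Proof.* Let $z_1,\dots,z_m$ be a $\frac12$-net of the unit sphere of $F$, with $m\le5^n$. Let $(z_{l,i})_i$ be an approximating sequence for $z_l$. Define a Euclidean norm $Q^{1/2}$ on $\mathbb R^m$ by
$$Q(a)=|a|^2+4^j\Big|\sum_la_lz_l\Big|^2+\sum_{i\ge j}4^i\Big|\sum_la_l(z_l-z_{l,i})\Big|^2.$$

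Suppose that $Q(a)\le1$. Apply Lemma 3.1 to $\sum_la_lz_l$, with $x_i=0$ for $i<j$ and $x_i=\sum_la_lz_{l,i}$ for $i\ge j$. This is allowed because $|x_i|_1\le\sqrt mN_i\le N_{i+1}$. Hence the map $a\mapsto\sum a_lz_l$ has norm at most $3$.

On the other hand, $Q(e_l)\le2+4^j\beta(F)^2$, and the convex hull of the net contains $\frac12B_F$. So $F$ is isomorphic to a quotient of a Euclidean space, with the stated constant. ∎

**Corollary 3.3.** *The space $\mathfrak X$ is reflexive.*

*Proof.* If $\dim F=n=8^j$, then $d(F,\ell_2^n)\lesssim n^{1/3}$. Thus $\mathfrak X$ contains neither $\ell_1$ nor $c_0$, and James' theorem [LT, I, Section 1.c] applies. ∎

Let $\Gamma$ be a countable set and let $t:\Gamma\to\{0,1,2,\dots\}$. Denote by $Z_t$ the completion of $c_{00}(\Gamma)$ under the $1$-unconditional norm
$$\|v\|_t=\max\Big\{\|v\|,\ \Big(\sum_{\gamma}4^{t(\gamma)}v(\gamma)^2\Big)^{1/2}\Big\}.$$
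Suppose that $\|v\|_t\le1$. Restricting the $j$-th term of an approximating sequence for $v$ to $\{t<j\}$ gives vectors $v^{(j)}$ with
$$\operatorname{supp}v^{(j)}\subset\{t<j\},\qquad|v^{(j)}|_1\le N_j,\qquad\sum_{j\ge0}4^j|v-v^{(j)}|^2\le3.\tag{6}$$

**Proposition 3.4.** *The identity of $Z_t$ factors through $\mathfrak X$ with an absolute constant. In particular, $\mathfrak X$ contains a complemented copy of $\ell_2$.*

*Proof.* Choose disjoint sets $\Delta_\gamma\subset\mathbb N$ of cardinality $\max\{1,N_{t(\gamma)}^2\}$. Let $J$ be the $\ell_2$-isometry given by $Je_\gamma=(\#\Delta_\gamma)^{-1/2}1_{\Delta_\gamma}$. If $v^{(j)}$ is as in (6), then $|Jv^{(j)}|_1\le N_j^2$. Lemma 3.1 yields $\|J:Z_t\to\mathfrak X\|\lesssim1$.

The adjoint $J^*$ is contractive on both $\ell_1$ and $\ell_2$, so $\|J^*x\|\le\|x\|$. If $\|x\|\le1$ and $(x_j)$ is an approximating sequence for $x$, then
$$|1_{\{t>j\}}J^*x|\le|x-x_j|+N_j/N_{j+1}\le|x-x_j|+4^{-j}.$$
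Squaring and summing with weights $4^{j+1}$ gives $\|J^*x\|_t\lesssim1$. Since $J^*J=I$, the first assertion follows.

For the second, take $\Gamma=\mathbb N$ and $t(k)=k$. Since $\|v\|\le|v|_1$, the space $Z_t$ is then a weighted $\ell_2$ space. ∎

## 4. A resolvent which is bounded on $\ell_1$

For a positive matrix $A$, the function $z\mapsto\langle Az,z\rangle+|z-x|^2$ is minimized at $z=(I+A)^{-1}x$. The resolvent $M=(I+A)^{-1}$ satisfies (7) and (8) below with no error term, but its norm on $\ell_1$ may grow with the dimension. We show that a small error makes that norm independent of the dimension.

**Proposition 4.1.** *For every $\varepsilon>0$ there is $b(\varepsilon)\ge1$ with the following property. Let $A$ be a symmetric $n\times n$ matrix with $0\le A\le4I$. Then there is a symmetric matrix $E$, with $0\le E\le I$ and $\|E\|_1\le b(\varepsilon)$, such that $M=I-E^2$ satisfies*
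$$\langle AMx,Mx\rangle+|x-Mx|^2\le\langle(I-M)x,x\rangle+\varepsilon|x|_1^2,\tag{7}$$
$$\langle(I-M)x,x\rangle+|z-Mx|^2\le\langle Az,z\rangle+|z-x|^2+\varepsilon(|x|_1+|z|_1)^2\tag{8}$$
*for all $x,z\in\mathbb R^n$.*

*Proof.* Put $G=I+A$. For $r\in\mathbb N$, obtain $A_r$ from $A$ by replacing each entry of modulus at most $1/r$ by zero. The rows of $A$ have Euclidean norm at most $4$. So each row of $A_r$ has at most $16r^2$ nonzero entries and has $\ell_1$ norm at most $16r$. Since $A_r$ is symmetric, its norm is at most $16r$ on both $\ell_1$ and $\ell_2$.

Let $g(s)=(1+\max\{s,0\})^{-1}$. Fix polynomials $p_r$ with $0\le p_r\le1$ and $|p_r-g|\le1/r$ on $[-16r,16r]$. Put $R_r=p_r(A_r)$. Then $0\le R_r\le I$, and $\|R_r\|_1$ is bounded in terms of $r$ alone.

Let $\Xi$ be the set of all $\xi=(n,A,k,l)$ with $A$ as in the statement and $1\le k,l\le n$. Define uniformly bounded functions on $\Xi$ by
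$$\varphi_r(\xi)=|\langle(GR_r-I)e_k,e_l\rangle|+|\langle(R_rGR_r-R_r)e_k,e_l\rangle|.$$

*Claim.* For every ultrafilter $\mathcal U$ on $\Xi$ we have $\lim_r\lim_{\mathcal U}\varphi_r=0$.

Let $\mathcal H$ be the ultraproduct of the spaces $\ell_2^{n(\xi)}$. Let $\mathbf A,\mathbf A_r,\mathbf R_r$ be the induced operators on $\mathcal H$. Call the class of a family $(e_{i(\xi)})_\xi$ a coordinate vector. Let $\mathcal S$ be the closed span of the coordinate vectors, and let $B$ be the compression of $\mathbf A$ to $\mathcal S$. Thus $0\le B\le4I$.

The columns of $A_r$ have boundedly many nonzero entries. Hence $\mathcal S$ is invariant under $\mathbf A_r$, and therefore under $\mathbf R_r$.

Let $e$ be a coordinate vector. The sequence $(\mathbf A_re)_r$ has orthogonal increments and is bounded by $4$, so it converges in $\mathcal S$. Its limit is $Be$, because $|\langle(\mathbf A-\mathbf A_r)e,e'\rangle|\le1/r$ for every coordinate vector $e'$.

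So the self-adjoint operators $\mathbf A_r|_{\mathcal S}$ converge pointwise, on a dense subspace, to the bounded operator $B$. After complexification, this implies strong resolvent convergence. Hence $f(\mathbf A_r|_{\mathcal S})\to f(B)$ strongly for every bounded continuous $f$ [RS, Theorems VIII.25(a) and VIII.20(b)]. Taking $f=g$, we get $\mathbf R_r\to(I+B)^{-1}$ strongly on $\mathcal S$.

Let $e$ and $e'$ be the classes of $(e_{k(\xi)})_\xi$ and $(e_{l(\xi)})_\xi$. Then
$$\lim_{\mathcal U}\varphi_r=|\langle(I+B)\mathbf R_re-e,e'\rangle|+|\langle(I+B)\mathbf R_re-e,\mathbf R_re'\rangle|.$$
This tends to zero as $r\to\infty$, which proves the claim.

By the claim and dominated convergence, $\varphi_r\to0$ weakly in $\ell_\infty(\Xi)=C(\beta\Xi)$. Put $\delta=\varepsilon/12$. Mazur's theorem gives a finite convex combination with $\sum_r\theta_r\varphi_r\le\delta$ on all of $\Xi$. Set $R=\sum_r\theta_rR_r$. Expanding in coordinates, and using the convexity of $y\mapsto\langle Gy,y\rangle$, we obtain
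$$|\langle GRx-x,z\rangle|\le\delta|x|_1|z|_1,\qquad\langle GRx,Rx\rangle\le\sum_r\theta_r\langle GR_rx,R_rx\rangle\le\langle Rx,x\rangle+\delta|x|_1^2.$$

Fix a polynomial $q$ with $0\le q\le1$ and $|1-q(s)^2-s|\le\delta$ on $[0,1]$. Put $E=q(R)$. The coefficients $\theta_r$ and all the polynomials are independent of $n$ and $A$. So $\|E\|_1$ is bounded in terms of $\varepsilon$ alone.

The matrix $M=I-E^2$ is within $\delta$ of $R$ in the Euclidean operator norm. Since $0\le G\le5I$ and $|\cdot|\le|\cdot|_1$, it follows that
$$|\langle GMx-x,z\rangle|\le\varepsilon|x|_1|z|_1,\qquad\langle GMx,Mx\rangle\le\langle Mx,x\rangle+\varepsilon|x|_1^2.$$

The left side of (7) equals $\langle GMx,Mx\rangle-2\langle Mx,x\rangle+|x|^2$, so (7) follows. Moreover,
$$|z-Mx|^2\le\langle G(z-Mx),z-Mx\rangle\le\langle Gz,z\rangle-2\langle x,z\rangle+\langle Mx,x\rangle+\varepsilon(|x|_1+|z|_1)^2.$$
Adding $\langle(I-M)x,x\rangle$ gives (8). ∎

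## 5. Finite dimensional subspaces of $\mathfrak X$

This section proves the local form of Theorem A.

**Proposition 5.1.** *The identity of every finite dimensional subspace $F$ of $\mathfrak X$ factors through $\mathfrak X$ with an absolute constant.*

After a small perturbation, we may assume that $F\subset H=\operatorname{span}\{e_1,\dots,e_n\}$. Let $P$ be the orthogonal projection of $H$ onto $F$. Fix $L\ge2$ with $N_L\ge n$.

**The backward recursion.** Set $S_L=I-P$. For $j=L-1,\dots,1$, apply Proposition 4.1 to $A=4S_{j+1}$ and $\varepsilon_j$. Call the resulting matrix $E_j$, and put
$$S_j=E_j^2,\qquad M_j=I-S_j.$$
For $1\le j\le L$ let $Q_j(x)=4^j\langle S_jx,x\rangle$. Multiplying (7) and (8) by $4^j$ gives, for $1\le j<L$,
$$Q_{j+1}(M_jx)+4^j|S_jx|^2\le Q_j(x)+2^{-j}\qquad\text{if }|x|_1\le N_j^2,\tag{9}$$
$$Q_j(x)+4^j|z-M_jx|^2\le Q_{j+1}(z)+4^j|z-x|^2+2^{-j}\qquad\text{if }|x|_1+|z|_1\le N_j^2.\tag{10}$$

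**Lemma 5.2.** *If $y\in F$ and $\|y\|\le1$, then $\sum_{j=1}^{L-1}4^j|S_jy|^2\lesssim1$.*

*Proof.* Let $(y_j)$ be an approximating sequence for $y$. Sum (10) with $x=y_{j-1}$ and $z=y_j$. The forms $Q_j$ telescope. Since $S_Ly=0$, we have $Q_L(y_{L-1})\le4^L|y-y_{L-1}|^2\le4$. Thus
$$\sum_{j=1}^{L-1}4^j|y_j-M_jy_{j-1}|^2\le5+\sum_{j=1}^{L-1}4^j|y_j-y_{j-1}|^2\lesssim1.$$
It remains to observe that $|S_jy|\le|y_j-M_jy_{j-1}|+|y-y_j|+|y-y_{j-1}|$. ∎

**Lemma 5.3.** *Let $x_1,\dots,x_L\in H$ satisfy $|x_j|_1\le N_j^2$. Put $u_1=x_1$ and $u_{j+1}=x_{j+1}-M_jx_j$. Then*
$$\sum_{j=1}^L4^j|S_jx_j|^2\le2+4\sum_{j=1}^L4^j|u_j|^2.$$

*Proof.* Put $c_j=Q_j(x_j-u_j)$ for $j\le L$, and $c_{L+1}=0$. Note that $c_1=0$. We have
$$c_{j+1}+4^j|S_jx_j|^2\le Q_j(x_j)+2^{-j}.$$
For $j<L$ this is (9). For $j=L$ it holds because $S_L$ is an orthogonal projection. On the other hand,
$$Q_j(x_j)\le c_j+2\cdot4^j\langle S_jx_j,u_j\rangle\le c_j+\tfrac12\,4^j|S_jx_j|^2+2\cdot4^j|u_j|^2.$$
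Combine the two inequalities and sum over $j$. ∎

**The factorization.** Lemma 5.2 controls $|E_j^2y|$, whereas the defect of the contraction $M_j$ at $y$ has the larger size $|E_jy|$. We therefore couple two copies of $M_j$ so that their defects nearly cancel. For $1\le j<L$, define $K_j:H\oplus H\to H\oplus H$ and $C_j:H\oplus H\to H$ by
$$K_j(x,z)=\big(M_jx,\ (I-M_j^2)x+M_jz\big),\qquad C_j(x,z)=E_j(z-M_jx).$$
Since $I-M_j^2=E_j^2(I+M_j)$, multiplying out the block matrices gives
$$I-K_j^*K_j=(I-M_j^2)\begin{pmatrix}M_j^2&-M_j\\-M_j&I\end{pmatrix}=C_j^*(I+M_j)C_j.\tag{11}$$
In particular, $|K_js|^2+|C_js|^2\le|s|^2$. For $\bar y=(y,y)$, the cancellation takes the form
$$K_j\bar y-\bar y=(-S_jy,\ M_jS_jy),\qquad C_j\bar y=E_jS_jy.\tag{12}$$

Let $H_0=H\oplus H$ and $H_i=H$ for $i\ge1$. Put $W_j=H_0\oplus\dots\oplus H_{j-1}$, so that $W_1\subset\dots\subset W_L$. Define $\Lambda_j:H\oplus H\to W_j$ and $\Theta_j:W_j\to H\oplus H$ by $\Lambda_1=\Theta_1=I$ and
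$$\Lambda_{j+1}s=(\Lambda_jK_js,\ C_js),\qquad\Theta_{j+1}(w,v)=K_j^*\Theta_jw+C_j^*(I+M_j)v.$$
These operators have three properties.

* By (11) and induction, $\Theta_j\Lambda_j=I$.
* In the Euclidean norms, $\Lambda_j$ is a contraction. Hence $\Theta_j=\Lambda_j^*\operatorname{diag}(I,I+M_1,\dots,I+M_{j-1})$ has norm at most $2$.
* We have $\|\Lambda_j\|_1\le N_j$ and $\|\Theta_j\|_1\le N_j$.

To check the last property, write $b=b(\varepsilon_j)$. Then $\|K_j\|_1,\|K_j^*\|_1\le7b^4$, while $\|C_j\|_1\le2b^3$ and $\|C_j^*(I+M_j)\|_1\le9b^5$. Induction and (4) give the bounds.

Give $W_L$ the norm of $Z_t$, where $t=i$ on the coordinates of $H_i$. Let $\pi:H\oplus H\to H$ be the projection onto the first summand. Define
$$V:F\to Z_t,\quad Vy=\Lambda_L\bar y,\qquad\qquad U:Z_t\to F,\quad Uv=P\pi\Theta_Lv.$$
Then $UV=I_F$. In view of Proposition 3.4, the next two lemmas prove Proposition 5.1.

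**Lemma 5.4.** $\|V\|\lesssim1$.

*Proof.* Let $y\in F$ with $\|y\|\le1$, and write $Vy=(v_0,\dots,v_{L-1})$. Put $s_L=\bar y$ and $s_j=K_js_{j+1}$ for $1\le j<L$. Then $v_j=C_js_{j+1}$ for $j\ge1$, and $(v_0,\dots,v_{j-1})=\Lambda_js_j$. By (12),
$$|s_j-\bar y|\le\sqrt2\sum_{i=j}^{L-1}|S_iy|,\qquad|v_j|\le|s_{j+1}-\bar y|+|S_jy|\quad(j\ge1).$$
Also $|Vy|\le\sqrt2$. Lemma 5.2 and (1) therefore yield
$$\sum_{j=1}^L4^j|s_j-\bar y|^2\lesssim1,\qquad\sum_{j=0}^{L-1}4^j|v_j|^2\lesssim1.\tag{13}$$
The second inequality bounds the weighted Euclidean part of $\|Vy\|_t$.

For the other part, let $(y_j)$ be an approximating sequence for $y$. Put $w_0=0$ and $w_j=\Lambda_{\min\{j,L\}}(y_j,y_j)$ for $j\ge1$. Then $|w_j|_1\le2N_j^2\le N_{j+1}$. For $1\le j\le L$,
$$|Vy-w_j|\le|s_j-\bar y|+\sqrt2\,|y-y_j|+\sum_{i\ge j}|v_i|.$$
For $j>L$ we have $|Vy-w_j|\le\sqrt2\,|y-y_j|$. By (13) and (1), $\sum_j4^j|Vy-w_j|^2\lesssim1$. Lemma 3.1 gives $\|Vy\|\lesssim1$. ∎

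**Lemma 5.5.** $\|U\|\lesssim1$.

*Proof.* Let $\|v\|_t\le1$ and take $v^{(j)}$ as in (6). For $1\le j\le L$ set
$$(x_j,z_j)=\Theta_jv^{(j)},\qquad(u_j,u_j')=\Theta_j\big(v^{(j)}-v^{(j-1)}\big).$$
Then $|x_j|_1,|z_j|_1\le N_j^2$ and $\sum_j4^j(|u_j|^2+|u_j'|^2)\lesssim1$. We have $(x_1,z_1)=(u_1,u_1')$ and $\Theta_{j+1}v^{(j)}=K_j^*\Theta_jv^{(j)}$. Consequently
$$z_{j+1}=M_jz_j+u_{j+1}',\qquad x_{j+1}=M_jx_j+(I+M_j)S_jz_j+u_{j+1}.$$

Lemma 5.3, applied to $(z_j)$, gives $\sum_j4^j|S_jz_j|^2\lesssim1$. Hence $\sum_j4^j|x_{j+1}-M_jx_j|^2\lesssim1$. Applying Lemma 5.3 again, now to $(x_j)$, we get
$$\sum_{j=1}^L4^j|S_jx_j|^2\lesssim1.$$
With $x_0=0$, it follows that $\sum_{j=0}^{L-1}4^j|x_{j+1}-x_j|^2\lesssim1$. Moreover,
$$|Uv-x_L|\le2|v-v^{(L)}|+|S_Lx_L|\lesssim2^{-L}.$$
By (1), $\sum_{j=0}^L4^j|Uv-x_j|^2\lesssim1$.

For $j>L$ put $x_j=Uv$. This vector has $\ell_1$ norm at most $2\sqrt n\le N_{j+1}$. Lemma 3.1 now gives $\|Uv\|\lesssim1$. ∎

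## 6. The subspaces of $\mathfrak X$

We pass to arbitrary subspaces by identifying the ultrapowers of $\mathfrak X$.

**Proposition 6.1.** *Every subspace $Y$ of $\mathfrak X$ is isomorphic to a complemented subspace of $\mathfrak X$.*

*Proof.* Choose finite dimensional spaces $F_1\subset F_2\subset\cdots$ whose union is dense in $Y$. By Proposition 5.1, there are uniformly bounded operators $V_n:F_n\to\mathfrak X$ and $U_n:\mathfrak X\to F_n$ with $U_nV_n=I$. Fix a free ultrafilter $\mathcal U$ on $\mathbb N$.

The map $y\mapsto(V_ny)_n$, defined on $\bigcup F_n$, extends to an operator $Y\to\mathfrak X_{\mathcal U}$. By reflexivity, it has the left inverse $(x_n)_n\mapsto\text{weak-}\lim_{\mathcal U}U_nx_n$. So $Y$ is isomorphic to a complemented subspace $Y'$ of $\mathfrak X_{\mathcal U}$.

For $\gamma\in\Gamma=\mathbb N^{\mathbb N}/\mathcal U$, let $e_\gamma$ be the class of $(e_{\gamma(n)})_n$. Any sequence of distinct vectors $e_\gamma$ is isometrically equivalent to the basis of $\mathfrak X$. For $x=(x_n)_n\in\mathfrak X_{\mathcal U}$ put $x(\gamma)=\lim_{\mathcal U}x_n(\gamma(n))$.

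All finite partial sums of $\sum_\gamma x(\gamma)e_\gamma$ have norm at most $\|x\|$. The basis of $\mathfrak X$ is boundedly complete, so this series converges. It defines a contractive projection $R$ onto $[e_\gamma]_{\gamma\in\Gamma}$.

If $Rx=0$, then $\lim_{\mathcal U}|x_n|_\infty=0$, and so $\lim_{\mathcal U}|x_n|=0$ by (5). Hence each finite dimensional subspace of $\ker R$ is an ultraproduct of subspaces $G_n\subset\mathfrak X$ of the same dimension, with $\lim_{\mathcal U}\beta(G_n)=0$. By Proposition 3.2, the finite dimensional subspaces of $\ker R$ are uniformly Euclidean. Therefore $\ker R$ is isomorphic to a Hilbert space.

Since $Y'$ is separable, it lies in the sum of a separable subspace of $\ker R$ and the closed span of countably many $e_\gamma$. It is complemented in that sum. Thus the identity of $Y$ factors through $\mathfrak X\oplus\ell_2$. By Proposition 3.4, it factors through $\mathfrak X\oplus\mathfrak X\simeq\mathfrak X$. ∎

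*Proof of Theorem A.* It remains to show that $\mathfrak X\oplus Y\simeq\mathfrak X$, for which we use Pełczyński's decomposition method. Realize $\mathfrak X$ on the index set $\mathbb N\times\mathbb N$. Place a copy of $Y$ in each row, and let $Y_\infty$ be the closed span of these copies. By symmetry of the basis, $Y_\infty\simeq Y\oplus Y_\infty$.

Proposition 6.1 gives a space $W$ with $\mathfrak X\simeq Y_\infty\oplus W$. Therefore
$$\mathfrak X\simeq Y\oplus Y_\infty\oplus W\simeq Y\oplus\mathfrak X.\qquad∎$$

**Proposition 6.2.** *Let $Y$ be a subspace of $\mathfrak X$ for which the inclusion $Y\to\ell_2$ is not compact. Then $Y\simeq\mathfrak X$. In particular, $Y$ has a symmetric basis.*

*Proof.* We first show that the basis of $\mathfrak X$ dominates every normalized block sequence $(z_k)$, with an absolute constant. Let $a\in c_{00}$ with $\|a\|\le1$. Take approximating sequences $(a^j)_j$ for $a$ and $(z_{k,j})_j$ for $z_k$. The vector $x_j=\sum_ka_k^jz_{k,j}$ has $\ell_1$ norm at most $N_j^2$. By disjointness of the supports,
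$$\Big|\sum_ka_kz_k-x_j\Big|\le\Big(\sum_ka_k^2|z_k-z_{k,j}|^2\Big)^{1/2}+2|a-a^j|.$$
Lemma 3.1 gives $\|\sum a_kz_k\|\lesssim1$.

By reflexivity and (5), $Y$ contains a normalized weakly null sequence $(y_k)$ with $\inf_k|y_k|_\infty>0$. Passing to a subsequence, we find $c>0$, a normalized block sequence $(z_k)$ and indices $n_k$ with $|z_k(n_k)|\ge c$. We may arrange that $\sum\|y_k-z_k\|\le c/2$.

The operators on $\mathfrak X$ given by $Te_k=y_k$ and $T'x=(x(n_k)/z_k(n_k))_k$ are bounded, and $\|T'T-I\|\le1/2$. Hence $Y\simeq\mathfrak X\oplus Y_0$ for a subspace $Y_0$ of $Y$. Theorem A completes the proof. ∎

**Remark 6.3.** Condition (4) bounds the $N_j$ only from below. Let $(\gamma_n)$ be any sequence with $1\le\gamma_n\uparrow\infty$. By Proposition 3.2, we may arrange in Theorem A that $d(F,\ell_2^n)\lesssim\gamma_n$ for every $n$-dimensional $F\subset\mathfrak X$.

## 7. Lower $\ell_2$ estimates

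To prove Theorem B we construct subspaces with large l.u.st. constant out of two dimensional pieces. This method comes from [Ke], [B] and [KT1]. In the version below only Rademacher averages need to be estimated, so the pieces need not form an unconditional decomposition with a good constant.

Let $\Omega$ be a finite set. For $i=1,2,3$, let $(f_k^i,g_k^i)_{k\in\Omega}$ be a biorthogonal system in a space $X_i$. For $c\in\mathbb R^\Omega$ set
$$R_i(c)=\mathbb E\Big\|\sum_k\epsilon_kc_kf_k^i\Big\|,\qquad R_i^*(c)=\mathbb E\Big\|\sum_k\epsilon_kc_kg_k^i\Big\|.$$
Let $D=\{\alpha\in\mathbb R^3:\alpha_1+\alpha_2+\alpha_3=0\}$, and put $\iota_k\alpha=(\alpha_if_k^i)_{i=1}^3$ for $\alpha\in D$. Let $F\subset X_1\oplus_\infty X_2\oplus_\infty X_3$ be the span of the planes $\iota_kD$.

**Lemma 7.1.** *If $\operatorname{lust}(F)<\lambda$, then there is a partition $\Omega=\Omega_1\cup\Omega_2\cup\Omega_3$ such that*
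$$|c|^2\lesssim\lambda\,R_i^*(c)\sum_{l\ne i}R_l(c)\qquad\text{whenever }\operatorname{supp}c\subset\Omega_i.\tag{14}$$

*Proof.* Put $d_1=(0,1,-1)$, $d_2=(1,0,-1)$ and $d_3=(1,-1,0)$. If an operator $T$ on $D$ satisfies $(Td_i)_i=0$ for all $i$, then it has three distinct invariant lines, so it is scalar. If it also has rank at most one, it is zero. By compactness,
$$\|T\|\lesssim\sum_{i=1}^3|(Td_i)_i|\qquad\text{whenever }\operatorname{rank}T\le1.$$

Regard the $g_k^i$ as functionals on $F$, and define $\pi_k:F\to D$ by $\pi_ky=(g_k^i(y))_{i=1}^3$. Take $y_\tau,y_\tau^*$ as in (2). For each $k$, the operators $\pi_k(y_\tau^*\otimes y_\tau)\iota_k$ have rank at most one and sum to $I_D$. Hence there is $i$ with
$$\sum_\tau|y_\tau^*(\iota_kd_i)|\,|g_k^i(y_\tau)|\gtrsim1.$$
Place $k$ in $\Omega_i$ for one such $i$.

Let $c$ be supported in $\Omega_i$. The Cauchy–Schwarz and Khintchine inequalities give
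$$|c|^2\lesssim\sum_\tau\mathbb E\Big|y_\tau^*\Big(\sum_k\epsilon_kc_k\iota_kd_i\Big)\Big|\cdot\mathbb E\Big|\sum_k\epsilon_kc_kg_k^i(y_\tau)\Big|.$$
Use independent signs in the two expectations and apply (2). This gives (14). ∎

*Proof of Theorem B.* We may assume that the basis is $1$-unconditional.

*Step 1: reductions.* The finite dimensional subspaces of some tail of $X$ have uniformly bounded l.u.st. constants. Otherwise, there would be finite dimensional subspaces $F_n$ with successive finite supports and $\operatorname{lust}(F_n)\to\infty$. Each $F_n$ is $1$-complemented in their closed span, so that span would fail l.u.st.

A lower $\ell_2$ estimate on a tail implies one on $X$, so we replace $X$ by this tail. By Section 1, $X$ does not contain $\ell_1^n$ uniformly. Thus (3) holds, with a common constant, in the span of any finite disjoint sequence and in its dual. In the rest of the proof, implicit constants may depend on $X$.

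Suppose that the lower $\ell_2$ estimate fails, and let $\eta>0$ be small. There are disjoint normalized vectors $x_1,\dots,x_N$ and scalars $a_1\ge\dots\ge a_N>0$ with
$$\sum_ka_k^2=1,\qquad\Big\|\sum_ka_kx_k\Big\|\le\eta^4.$$
Identify the span of the $x_k$ with $\mathbb R^N$. For $A\subset\{1,\dots,N\}$ put $\nu(A)=\sum_{k\in A}a_k^2$.

*Step 2: pairs of intervals.* Call a nonempty interval $I$ *thin* if it has a subset $A$ with
$$\nu(A)\ge\tfrac12\nu(I),\qquad\|a1_A\|\le\eta^2\nu(I)^{1/2}.$$
Singletons are not thin. If $I$ is not thin, then taking $A=I$ shows that $\nu(I)<\eta^4$.

Starting from the left, repeatedly remove the shortest thin initial interval of what remains of $\{1,\dots,N\}$. What is left at the end has measure less than $\eta^4$. For a removed interval $I$, let $I^-$ be $I$ without its last point. Then $I^-$ is nonempty and not thin. Since $(a_k)$ is nonincreasing,
$$\nu(I)\le2\nu(I^-)<2\eta^4.$$

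Sort the removed intervals into classes according to the dyadic range $[2^{-l},2^{-l+1})$ containing $\nu(I)$. Within each class form disjoint pairs $(J,I)$, with $J$ to the left of $I$, leaving at most one interval unpaired. The unpaired intervals have total measure at most $8\eta^4$. In each pair, $\nu(I)/2\le\nu(J)\le2\nu(I)$. So, for small $\eta$, the left members $J$ have total measure at least $1/6$.

*Step 3: a biorthogonal system for each pair.* Fix a pair $(J,I)$. Let $p$ be the probability $\nu/\nu(I^-)$ on $I^-$, and let $\kappa$ be its largest atom. Every point of $J$ has $\nu$-measure at least $\kappa\nu(I^-)$. Hence $\#J\le4/\kappa$.

By Lozanovskii's theorem, there are a vector $u\ge0$ and a functional $h\ge0$ with $u_kh_k=p(\{k\})$. Both have norm one and are supported in $I^-$. Put
$$G=\{k\in I^-:\ u_k\le\eta^{-2}\nu(I^-)^{-1/2}a_k\}.$$
Then $\|a1_{I^-\setminus G}\|\le\eta^2\nu(I^-)^{1/2}$. Since $I^-$ is not thin, $p(G)>1/2$.

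Let $m$ be the largest power of two not exceeding $\max\{1,1/(4\kappa)\}$. Then $m\ge\#J/32$. There are disjoint sets $G_1,\dots,G_m\subset G$ with $p(G_l)\ge1/(4m)$. For $m=1$ take $G_1=G$. Otherwise $\kappa\le1/(4m)$, and a greedy selection gives such sets, each of measure less than $1/(2m)$.

Take a set $A$ witnessing that $J$ is thin. Let $\Omega_J$ consist of its $\min\{m,\#A\}$ heaviest points. Then
$$\nu(\Omega_J)\ge\nu(J)/64,\qquad\|a1_{\Omega_J}\|\le8\eta^2\nu(\Omega_J)^{1/2}.\tag{15}$$

Choose distinct rows $(\omega_{kl})_{l=1}^m$, $k\in\Omega_J$, of an $m\times m$ Hadamard matrix. For $k\in\Omega_J$ define
$$f_k=\sum_{l=1}^m\omega_{kl}\,u1_{G_l},\qquad g_k=\sum_{l=1}^m\frac{\omega_{kl}}{m\,p(G_l)}\,h1_{G_l}.$$
This system is biorthogonal. Coordinatewise, the moduli of $f_k$ and $g_k$ are at most $u1_G$ and $4h$ respectively. Since $\nu(\Omega_J)\le4\nu(I^-)$, we also have, coordinatewise,
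$$\Big(\sum_{k\in\Omega_J}a_k^2f_k^2\Big)^{1/2}\le\nu(\Omega_J)^{1/2}u1_G\le2\eta^{-2}a1_I.\tag{16}$$

*Step 4: the contradiction.* Let $\Omega$ be the union of the sets $\Omega_J$. By (15) and Step 2, $\nu(\Omega)\ge1/384$. Consider three biorthogonal systems indexed by $\Omega$:

* $(x_k,x_k^*)$ in $X_1=[x_k]_{k\in\Omega}$, where the $x_k^*$ are the coordinate functionals;
* $(\eta f_k,\eta^{-1}g_k)$ in the span $X_2$ of the $x_l$ with $l$ in a right member of a pair;
* $(\eta^2e_k,\eta^{-2}e_k)$ in $X_3=\ell_2(\Omega)$.

The spaces $X_1$ and $X_2$ are disjointly supported, and we may take the $x_k$ finitely supported. By Dvoretzky's theorem, a $2$-isomorphic copy of $X_3$ can be placed after both. So the direct sum of the three spaces embeds in $X$ with an absolute constant. Lemma 7.1 therefore applies with $\lambda\lesssim1$. We estimate the three sets of the resulting partition.

If $k\in\Omega_1$, then (14) with $c=e_k$ gives $1\lesssim\eta+\eta^2$. Hence $\Omega_1$ is empty when $\eta$ is small.

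Next let $c=a1_{\Omega_2\cap\Omega_J}$. By (3), $R_2^*(c)\lesssim\eta^{-1}|c|$. By (15), $R_1(c)+R_3(c)\le9\eta^2\nu(\Omega_J)^{1/2}$. Then (14) gives $|c|\lesssim\eta\,\nu(\Omega_J)^{1/2}$. Squaring and summing over the pairs yields $\nu(\Omega_2)\lesssim\eta^2$.

Finally let $c=a1_{\Omega_3}$. Then $R_3^*(c)=\eta^{-2}|c|$ and $R_1(c)\le\eta^4$. By (3) and (16), $R_2(c)\lesssim\eta\cdot\eta^{-2}\|a\|\le\eta^3$. So (14) gives $|c|\lesssim\eta$, that is, $\nu(\Omega_3)\lesssim\eta^2$.

Altogether $1/384\le\nu(\Omega)\lesssim\eta^2$, which is false for small $\eta$. ∎

*Proof of Corollary C.* Clearly the first assertion implies the other two. Under either of the other two, $X$ has a normalized unconditional basis. By Theorem B, this basis dominates the unit vector basis of $\ell_2$. If $X$ has type $2$, the reverse domination follows from unconditionality.

Suppose instead that all quotients of $X$ have unconditional bases. By Step 1 above, $X$ contains neither $\ell_1$ nor $c_0$, so it is reflexive. Every subspace of $X^*$ is then the dual of a quotient of $X$, and hence has an unconditional basis. Theorem B, applied to $X^*$, shows that the dual basis dominates the unit vector basis of $\ell_2$. By duality, the basis of $X$ is dominated by that of $\ell_2$. ∎

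Two questions remain open.

**Problem 1.** Does every subspace of $\mathfrak X$ have an unconditional basis?

By Proposition 6.2, only the subspaces whose inclusion into $\ell_2$ is compact are in question.

**Problem 2.** If every subspace of a Banach space has l.u.st., must the space have cotype $2$?
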